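\documentclass[11pt]{article}
\usepackage{amsmath, amssymb}

\title{Curvature, diameter, and polynomial finiteness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\def\Z{\mathbf{Z}}
\def\Q{\mathbf{Q}}
\def\R{\mathbf{R}}
\def\M{\mathcal{M}}
\def\N{\mathcal{N}}
\def\F{\mathcal{F}}
\def\qed{\ QED }
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\ch}{ch}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}
\maketitle

This paper proves a substitute for a finiteness statement proposed by
Grove (\cite{Grove}, 5.7). Let $\M(n,D,v)$ be the class of closed connected
Riemannian $n$-manifolds with sectional curvature $\geq -1$, diameter
$\leq D$ and volume $\geq v$. Gromov's bound on their Betti numbers does not
involve $v$ \cite{Gromov}. Grove asked whether the number of rational homotopy
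types of the simply connected ones also stays bounded as $v\to 0$.
It does not. Fang and Rong gave counterexamples in dimensions $\geq 22$
\cite{FR}, and Totaro gave nonnegatively curved ones in dimension 6
\cite{Totaro}. Further families are due to Dessai \cite{Dessai} and Herrmann
\cite{Herrmann}. Totaro asked what might be true instead, in the absence of
an upper curvature bound.

We show that the growth is never worse than polynomial, even when manifolds
are counted up to diffeomorphism. Namely, \emph{for each $n\neq 4$ and $D$
there is a number $C$ such that, for all $v\leq 1/2$, the simply connected
manifolds in $\M(n,D,v)$ have at most $v^{-C}$ diffeomorphism types}
(Theorem \ref{diffeo}). For $n=4$ the same holds for homeomorphism types.
We also show that \emph{for every $M$ in $\M(n,D,v)$, simply connected or not,
the torsion subgroup of $H_*(M,\Z)$ has order at most $v^{-C}$}
(Theorem \ref{torsion}). Both bounds are sharp apart from the exponent.
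For the first, Totaro's examples already give a positive power of $1/v$
rational homotopy types. For the second, lens spaces suffice.

Finiteness for fixed $v$ is the theorem of Grove and Petersen \cite{GP}
for homotopy types, and of Grove, Petersen and Wu \cite{GPW} for
diffeomorphism types in high dimensions. The quantitative arguments describe
a manifold by the nerve of a cover whose cardinality is a power of $1/v$.
Counting nerves, or estimating the minors of their boundary matrices, gives
bounds which are exponential in a power of $1/v$. We know of no earlier
subexponential bound without an upper bound on curvature. With such a bound,
simply connected manifolds are described by the structure theorem of Petrunin
and Tuschmann \cite{PT}. One consequence of our theorem is that the number of
simply connected $\delta$-pinched manifolds of a given even dimension, finite by
Weinstein \cite{Weinstein} and Cheeger \cite{Cheeger}, is at most polynomial
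in $1/\delta$.

The proof starts from Gromov's argument, in the form which produces a complex
with a bounded number of cells; that form is due to Weiss \cite{Weiss}.
Gromov's argument alternates between covering a ball by smaller balls, which
happens a bounded number of times, and compressing a ball, which may happen
any number of times. We compress by flows which at most double lengths, and we
show that after $O(\log (1/v))$ compressions a ball can be contracted outright.
As a result, $M$ has a chain model whose rank is bounded independently of $v$
and whose entries are polynomial in $1/v$. We lift this model to a nilpotent
quotient of Kan's loop group. The count of homotopy types then comes from the
polynomial growth of nilpotent groups. Finally we bound the Pontryagin classes
and apply surgery.

These results count manifolds. They do not show that any particular manifold
fails to have nonnegative curvature, and they do not decide Bott's conjecture
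or the three questions at the end of \cite{Totaro}. Section \ref{questions}
lists some other problems which remain open.

Throughout, $n\geq 2$, $0<v\leq 1/2$, and $P=1/v$. The letters $C$ and $c$
denote positive constants which may change from line to line. They depend only on
$n$, $D$, and the degrees under discussion. Since $P\geq 2$, a constant factor
can always be absorbed into $P^C$. We write $|xy|$ for distance, $d_Q$ for the
distance function from a point or set $Q$, and $B(p,r)$ for an open ball.

\section{Contracting balls with Lipschitz control}

The volume bound enters through the following result.

\begin{theorem}
\label{contract}
Let $M\in\M(n,D,v)$, and let $A\subset M$ be a nonempty set of diameter at most
$s$, where $s\leq P^{-C}$. Then there is a homotopy $A\times[0,T]\to M$ from the
inclusion to a constant map, with $T\leq P^Cs$, which is $1$-Lipschitz in each
variable.
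\end{theorem}

Without the Lipschitz bound, contractibility of this kind is in \cite{GP}.
Mitsuishi and Yamaguchi obtained Lipschitz contractions of sufficiently small
balls \cite{MY}, using the concave functions of Perelman \cite{Perelman} and
Kapovitch \cite{Kapovitch}. We use a variant of those functions. To obtain
polynomial constants, we do not ask the function to have a maximum, and we let
the set drift while it shrinks.

We need the following facts about gradient flows (\cite{Petrunin}, section 2).
A function $f$ is $\lambda$-concave if $(f\circ\gamma)''\leq\lambda$, as a
distribution, for all unit speed geodesics $\gamma$. Suppose that $f$ is also
$1$-Lipschitz. Then its gradient curves have speed $\leq 1$, and $f$ increases along
them at the rate $|\nabla f|^2$, where $|\nabla f|$ is at least as large as any
derivative of $f$ in a unit direction. The distance $\ell$ between two gradient
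curves satisfies $\ell'\leq\lambda\ell$, as long as $f$ is $\lambda$-concave along
a shortest path between them. Finally, for $0<t\leq 1$, the function $d_Q$ is
$(2/t)$-concave wherever $d_Q\geq t$, by Hessian comparison.

{\bf Proof. }By Bishop's inequality, there is $r_0=cv^{1/n}\leq 1$ such that
balls of radius $r_0$ have volume $\leq v/2$. In particular, $\diam M\geq r_0$.
Choose $p\in A$, and let $\mu$ be the normalized volume measure on
$M-B(p,r_0)$, a set of volume $\geq v/2$.

Let $z\in M$, and let $X\in T_zM$ be a unit vector. For almost every $q$ there is a
unique unit vector $u_q\in T_zM$ pointing to $q$. By Bishop's inequality in polar
coordinates at $z$, the points $q$ with $|\langle u_q,X\rangle|\leq\theta$ form a
set of volume $\leq C\theta$. Taking $\theta=cv$, we get
\begin{equation}
\label{spread}
\int\langle u_q,X\rangle^2\,d\mu(q)\geq cv^2.
\end{equation}

Let $\phi(t)=t/2-t^2/(16s)$, and define a function on $B(p,3s)$ by
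$$f(z)=\int\phi(|qz|-|qp|)\,d\mu(q).$$
For $|t|\leq 3s$ we have $0<\phi'(t)<1$ and $\phi''(t)=-1/(8s)$. Thus $f$ is
$1$-Lipschitz. We may assume $s\leq r_0/6$, so that each $d_q$ is
$(4/r_0)$-concave on $B(p,3s)$. Along a unit speed geodesic in this ball, the
chain rule, Fubini's theorem and (\ref{spread}) give
$$f''\leq \frac{4}{r_0}-\frac{cv^2}{8s}\leq-\frac{c'v^2}{s},$$
where the last inequality holds because $s\leq P^{-C}$.

Apply the gradient flow of $f$ to $A$ for time $s/2$. As long as two of the moving
points are at distance $\leq s$, the shortest paths between them lie in $B(p,3s)$.
So all distances decrease, and at the end they have been multiplied by at most
$\kappa=e^{-c'v^2/2}$. Repeat this with the image of $A$, a new center $p$,
and $\kappa s$ in place of $s$, and so on. The times add up to
$T=s/(2(1-\kappa))\leq Cs/v^2$. The concatenated homotopy is $1$-Lipschitz in each
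variable, and it extends to time $T$ as a constant map. \qed

\begin{corollary}
\label{nerve}
For $M\in\M(n,D,v)$ and $s\leq P^{-C}$, there is a simplicial complex $\N$ of
dimension $\leq C$ with at most $Cs^{-n}$ simplices, together with maps
$\pi\colon M\to\N$ and $\iota\colon\N\to M$, as follows. The map $\pi$ is
$(C/s)$-Lipschitz, the map $\iota$ is $P^Cs$-Lipschitz on each simplex, and
$\iota\pi$ is homotopic to the identity by a homotopy whose tracks have diameter
$\leq P^Cs$.
\end{corollary}

{\bf Proof. }Let $\N$ be the nerve of the cover by the $2s$-balls about a maximal
$s$-separated set, and let $\pi$ be given by the usual partition of unity.
The bounds on $\N$ and $\pi$ follow from the Bishop-Gromov inequality.
By Theorem \ref{contract}, an $L$-Lipschitz map $\partial\Delta^j\to M$ with
$j\geq 2$ and $L\leq P^{-C}$ extends to a $P^CL$-Lipschitz map of $\Delta^j$:
use the contraction on a collar and a constant inside. Send the vertices of $\N$
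to the centers of the balls and the edges to shortest paths, and extend over the
skeleta in this way. Then $\iota\pi$ moves points by at most $P^Cs$. The homotopy is
built by the same coning, over the cells $\sigma\times[0,1]$ for a fine
triangulation of $M$. \qed

We also need a Lipschitz form of Gromov's critical point lemma, which does not
involve the volume. Put
$$\epsilon=1/20,\qquad R=1500,\qquad \Lambda=2R/\epsilon,\qquad
r_*=\min(1,\tfrac12\diam M)/R.$$
For $p\in M$ and $0<r\leq r_*$, let $h$ be the distance from the nonempty set
$M-B(p,Rr)$. Then $h(p)=Rr$ and $h(z)\geq Rr-|pz|$. Say that $p$ is \emph{good at
scale $r$} if
$$h(z)\leq Rr-|pz|+\epsilon r\quad\text{for all }z\in B(p,6r),$$
and \emph{bad at scale $r$} otherwise. A list of scales is \emph{separated} if
each is at least $\Lambda$ times the next.

\begin{lemma}
\label{scales}
(1) If $p$ is good at scale $r$, there is a homotopy
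$B(p,5r)\times[0,24r]\to B(p,6r)$ from the inclusion to a map into $B(p,r/2)$.
It is locally $2$-Lipschitz in space and $1$-Lipschitz in time.

(2) A separated list of scales at which $p$ is bad has at most $N=N(n)$ terms.
\end{lemma}

{\bf Proof. }On $B(p,6r)$, the function $h$ is $\lambda$-concave for
$\lambda=2/((R-6)r)$. So is $d_q$, for any $q$ with $|pq|=Rr$.

(1) Use the gradient flow of $h$. Since $h$ increases along it and $p$ is good,
the distance of a moving point from $p$ never exceeds an earlier value by more than
$\epsilon r$. So the flow starting in $B(p,5r)$ stays in $B(p,6r)$. If
$r/4\leq|pz|<6r$, the derivative of $h$ at $z$ in the direction of $p$ is at least
$$\frac{h(p)-h(z)}{|pz|}-\frac{\lambda|pz|}{2}\geq 1-4\epsilon-\frac{6}{R-6}
\geq\frac12.$$
Along the flow, $h$ starts above $Rr-5r$ and stays below $Rr+\epsilon r$.
Therefore each curve enters $B(p,r/4)$ before time $24r$, and afterwards it stays
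in $B(p,r/2)$. The local Lipschitz constant is at most $e^{24\lambda r}<2$.

(2) For each scale $r_i$ in the list, choose a point $z_i\in B(p,6r_i)$ where the
defining inequality fails, and a shortest path from $p$ to $z_i$. Since $h$ is
$1$-Lipschitz, $|pz_i|>\epsilon r_i/2$. Suppose that $r_i\geq\Lambda r_j$, and let
$\alpha$ be the angle between the two paths. The path to $z_i$ contains a point $q$
with $|pq|=Rr_j$. By semiconcavity of $d_q$,
$$Rr_j-|pz_j|+\epsilon r_j<|z_jq|\leq Rr_j-|pz_j|\cos\alpha+\frac{36r_j}{R-6}.$$
This gives $1-\cos\alpha>1/240$. So the initial directions of the paths are
separated by a fixed angle in $S^{n-1}$. \qed

\section{A polynomial bound for torsion in homology}

The result of this section does not require simple connectivity.

\begin{theorem}
\label{torsion}
For every $M\in\M(n,D,v)$, the torsion subgroup of $H_*(M,\Z)$ has order at most
$v^{-C}$.
\end{theorem}

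We prove a stronger statement about chain complexes, which will be used again in
the next section. To keep track of constants, we treat all manifolds and all $v$
at once.

A \emph{weighted group} is a free abelian group with a basis, each basis element $e$
having a weight $w(e)\geq 1$. The \emph{size} of $x=\sum a_ee$ is
$|x|=\sum|a_e|w(e)$. We consider families of weighted groups, where each member of
the family comes with a number $P\geq 2$. A family of homomorphisms $f$ is
\emph{tame} if there is one constant $C$ such that $|f(e)|\leq(Pw(e))^C$ for all
members of the family and all basis elements. It follows that $|f(x)|\leq(P|x|)^C$
for all $x$. So sums and composites of tame maps are tame, and we have an
additive category.

In this section, complexes, chain maps and homotopies are taken in this category.
Constants may depend on the degree. The homotopy category of complexes is
triangulated, as for any additive category. A complex is \emph{bounded} if the whole
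family lies in a finite range of degrees. It is \emph{finite} if, in addition, its
ranks are at most $C$ and its weights are at most $P^C$. The cone of a map between
finite complexes is finite. The \emph{$d$-skeleton} $X_{\leq d}$ of a complex $X$ is
the subcomplex formed by the groups in degrees $\leq d$.

Let $X$ and $Y$ be bounded below. A chain map $X\to Y$ is \emph{thin} if, for every
$d$, its restriction to $X_{\leq d}$ factors up to homotopy through a finite complex.
Thinness is preserved by composing with any chain map on either side, by shifts, and
by direct sums of a bounded number of maps.

\begin{lemma}
\label{two}
Let $0\to X_i'\to X_i\to X_i''\to 0$, for $i=0,1,2$, be degreewise split exact
sequences of complexes, with maps from each sequence to the next. If
$X_0''\to X_1''$ and $X_1'\to X_2'$ are thin, then $X_0\to X_2$ is thin.
\end{lemma}

{\bf Proof. }Call a map $Z'\to Z$ of bounded complexes a modification if its cone is
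homotopy equivalent to a finite complex. A composite of modifications is a
modification, by the octahedral axiom. A map out of a bounded complex $Z$ factors
through a finite complex exactly when it becomes null-homotopic after some
modification of $Z$.

Let $Z$ be a skeleton of $X_0$. After a modification, the map $Z\to X_1''$ is
null-homotopic, so that $Z\to X_1$ lifts to $X_1'$ up to homotopy. This lift lands in
a skeleton of $X_1'$. So after a second modification, its composite with
$X_1'\to X_2'$ is null-homotopic. \qed

In particular, if the identity map of a complex is thin, then so is the identity map
of the cone of any map from a finite complex to it.

\begin{lemma}
\label{cells}
Let $X$ be a complex in degrees $\geq 0$ whose identity map is thin. Then there is a
homotopy equivalence $E\to X$, where $E$ lies in degrees $\geq 0$ and every skeleton
of $E$ is finite.
\end{lemma}

{\bf Proof. }Suppose that $E$ has been constructed in degrees $<j$, and that for the
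cone $Y$ of $E\to X$, the inclusion $Y_{\leq j-1}\to Y$ is null-homotopic. For $j=0$
this is vacuous. The identity of $Y$ is thin, so $Y_{\leq j}\to Y$ factors up to
homotopy through a finite complex $F$. The map $F\to Y$ is null-homotopic on
$F_{\leq j-1}$. Hence we may replace $F$ by $F/F_{\leq j-1}$.

Now $F_j$ is a subcomplex of $F$, and it contains the image of $Y_{\leq j}$. Put
$E_j=F_j$. The map from $F_j$ to the cycles in $Y_j=X_j\oplus E_{j-1}$ defines the
differential on $E_j$ and the map $E_j\to X_j$. The new cone is the cone of
$F_j\to Y$. Its $j$-skeleton is still $Y_{\leq j}$, and the inclusion of this
skeleton is now null-homotopic.

Continuing, we get $E\to X$ such that the inclusion of each $j$-skeleton of the cone
has a null-homotopy $h^{(j)}$. Then $h_j=h^{(j)}(1-h_{j-1}\partial)$ defines a
contraction of the cone. \qed

For an open set $U\subset M$, let $S(U)$ be the complex of Lipschitz singular chains,
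where a simplex $\sigma$ has weight $\max(1,\Lip\sigma)$. Its homology is
$H_*(U,\Z)$. A homotopy $U\times[0,1]\to U'$ which is locally $P^C$-Lipschitz induces
a tame chain homotopy, by the prism construction. We call a family of inclusions
$U\subset U'$ thin if $S(U)\to S(U')$ is thin. The next lemma is a chain-level form of
Gromov's covering lemma.

\begin{lemma}
\label{cover}
Fix $d\geq 0$. Consider a family of open sets $U$, each covered by at most $C$ balls
$B(x_\alpha,s/2)$ with $s\geq P^{-C}$. Put $B_\alpha^i=B(x_\alpha,30^is)$. Suppose
that the inclusions $B^i_\alpha\subset B(x_\alpha,10\cdot 30^is)$ are thin for
$0\leq i\leq d$. Then the map $S(U)_{\leq d}\to S(\bigcup_\alpha B_\alpha^{d+1})$
factors up to homotopy through a finite complex.
\end{lemma}

{\bf Proof. }Let $S'\subset S(\bigcup B^0_\alpha)$ be spanned by the simplices which
lie in a single $B^0_\alpha$. A simplex of weight $w$ in $U$ is cut into such
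simplices by $m\leq C\log(Pw)$ barycentric subdivisions. The usual subdivision
operator and homotopy therefore have at most $C^m\leq(Pw)^C$ terms. Each term is the
given simplex composed with an affine map of standard simplices. So
$S(U)\to S(\bigcup B_\alpha^0)$ factors through $S'$ up to tame homotopy.

For a nonempty set $I$ of indices, let $B_I^i=\bigcap_{\alpha\in I}B_\alpha^i$. Let
$T^i$ be the total \v Cech complex, whose $k$th column is
$\bigoplus_{|I|=k+1}S(B_I^i)$. The augmented rows of $T^0\to S'$ have a
weight-preserving contraction, given by the least $\alpha$ for which $B^0_\alpha$
contains a given simplex. So $T^0\to S'$ is a tame homotopy equivalence.

If $B^i_I$ is nonempty and $\alpha\in I$, then
$$B_I^i\subset B_\alpha^i\subset B(x_\alpha,10\cdot30^is)\subset B_I^{i+1}.$$
Hence $T^i\to T^{i+1}$ is thin on each column, for $i\leq d$. Let $T^i_{(k)}$ be the
subcomplex formed by the columns $\leq k$. By Lemma \ref{two} and induction on $k$,
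the map $T^i_{(k)}\to T^{i+k+1}_{(k)}$ is thin whenever $i+k\leq d$. The $d$-skeleton
of $S(U)$ maps into $T^0_{(d)}$. We conclude by taking $i=0$ and $k=d$. \qed

\begin{theorem}
\label{thin}
For the family of all pairs $(M,v)$ with $M\in\M(n,D,v)$, the identity map of $S(M)$
is thin.
\end{theorem}

{\bf Proof. }Say that a ball $B(p,r)$ with $r\leq r_*$ has \emph{depth at least $j$}
if every point of $B(p,10r)$ is bad at some separated list of $j$ scales in
$[\Lambda r,r_*]$. We prove the following claim by downward induction on $j$.

\emph{For each $a$, the inclusions $B(p,r)\subset B(p,10r)$, for all balls of depth at
least $j$ with $P^{-a}\leq r\leq r_*$, form a thin family.}

For $j>N$ there are no such balls, by Lemma \ref{scales}(2). Assume the claim for
$j+1$ and all $a$. Given a ball of depth at least $j$, put $p_0=p$ and
$r_k=2^{-k}r$. Suppose that $p_k$ has been chosen, and that some point
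$p_{k+1}\in B(p_k,4r_k)$ is good at scale $r_k$. Then Lemma \ref{scales}(1) deforms
$B(p_k,r_k)$ into $B(p_{k+1},r_{k+1})$, inside $B(p_k,10r_k)$. Moreover
$B(p_{k+1},10r_{k+1})\subset B(p_k,10r_k)$.

We stop when there is no such good point, or when $r_k\leq P^{-b}r$ for a large
constant $b$. In either case $k\leq C\log P$. So the concatenated deformation of
$B(p,r)$ into $B(p_k,r_k)$ is locally Lipschitz with constant $C\,2^k\leq P^C$, and it
takes place in $B(p,10r)$. It remains to show that the inclusion
$B(p_k,r_k)\subset B(p,10r)$ is thin. We treat the two ways of stopping as separate
subfamilies.

Suppose that $r_k\leq P^{-b}r$. For $b$ large, Theorem \ref{contract} contracts
$B(p_k,r_k)$ in time at most $r$. This contraction stays in $B(p,10r)$, since
$|pp_k|\leq 8r-8r_k$. So the map on chains factors through $\Z$ up to homotopy.

Otherwise, every point of $B(p_k,4r_k)$ is bad at scale $r_k$. Fix $d$, and put
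$s=r_k/(30^{d+1}\Lambda)$. Then $s\geq P^{-a'}$, where $a'$ depends only on $n$, $D$,
$a$ and $d$. By the Bishop-Gromov inequality, $B(p_k,r_k)$ is covered by a bounded
number of balls $B(x_\alpha,s/2)$ with centers in it. For $i\leq d$, the ball
$B(x_\alpha,30^is)$ has depth at least $j+1$: add $r_k$ to the lists of bad scales.
So Lemma \ref{cover} applies. Its target $\bigcup B_\alpha^{d+1}$ lies in
$B(p_k,2r_k)\subset B(p,10r)$. Since $d$ is arbitrary, the claim follows.

Finally, $r_*\geq P^{-C}$, because $\diam M\geq cv^{1/n}$. Given $d$, put
$s=r_*/30^{d+1}$. By the Bishop-Gromov inequality, $M$ is covered by a bounded number
of balls of radius $s/2$. Apply Lemma \ref{cover} to $U=M$, using the claim for
$j=0$. \qed

{\bf Proof of Theorem \ref{torsion}. }By Theorem \ref{thin} and Lemma \ref{cells},
$H_*(M,\Z)$ is the homology of a complex whose differentials, in degrees $\leq n+1$,
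are integer matrices with at most $C$ rows and columns and with entries at most $P^C$
in absolute value. The torsion of $H_j$ is the torsion of the cokernel of
$\partial_{j+1}$. Its order divides a nonzero minor of that matrix, and so it is at
most $P^C$. \qed

Note that the ranks of this complex do not depend on $v$. In particular, $H_*(M,\Z)$
has at most $C$ generators, as Gromov showed.

\section{Polynomially many homotopy types}

We now pass from chain complexes to spaces.

\begin{theorem}
\label{homotopy}
The simply connected manifolds in $\M(n,D,v)$ have at most $v^{-C}$ homotopy types.
\end{theorem}

The idea that nilpotence turns polynomial bounds on the size of maps into polynomial
counts goes back to Gromov \cite{Dilatation}, for maps between fixed spaces. Here the
spaces vary, and we use Curtis's theorem (\cite{Curtis}; see also
\cite{CurtisSurvey}): if $G$ is a connected free simplicial group, then the $r$th term
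$\Gamma_rG$ of its lower central series is $(n+1)$-connected once $r\geq 2^{n+2}$.
Fix $r=2^{n+2}$.

{\bf Proof. }The Lipschitz singular simplices of $M$ form a simplicial set with the
homotopy type of $M$. Choose shortest paths from a base point to all other points.
They form a maximal tree whose edges have bounded weight. Let $X$ be the reduced
simplicial set obtained by collapsing this tree.

Let $G$ be Kan's loop group of $X$. Thus $G_j$ is free on the $(j+1)$-simplices of $X$
which are not in the image of $s_0$, and the classifying space $\overline WG$ is
homotopy equivalent to $M$. Since $M$ is simply connected, $G$ is connected. Each
generator has the weight of its simplex. Define the size of an element of $G_j$, or of
$G_j/\Gamma_r$, to be the least total weight of a word representing it. A face or
degeneracy of a generator is a word of length at most 2 in its faces or degeneracies,
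so these operators multiply sizes by at most $C$.

Let $A$ be the abelianization of $G$. Up to sign, its normalized chain complex is the
reduced normalized chain complex of $X$, shifted down by one. Normalization and the
Dold-Kan correspondence are given by universal integer combinations of simplicial
operators, so they are tame. Hence the normalized complex of $A$ is tamely equivalent
to a shift of the cone of $\Z\to S(M)$, and its identity map is thin by Theorem
\ref{thin}. Let $E$ be the complex given by Lemma \ref{cells}, and let $K(E)$ be the
corresponding simplicial abelian group. We get a simplicial homotopy equivalence
$$\psi\colon K(E)\to A.$$
The map $\psi$, a homotopy inverse, and the simplicial homotopies are all tame.

Let $L_s$ denote the degree $s$ part of the free Lie ring on a free abelian group. The
size of an element of $L_s$ is the least total weight of the letters needed to write
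it as a signed sum of $s$-fold brackets of generators. For a free group, we have
$\Gamma_s/\Gamma_{s+1}=L_s$, and for $s<r$ the two notions of size are polynomially
comparable. Indeed, an element of $L_s$ of size $\ell$ lifts to a product of
commutators of size $\leq C\ell$. Conversely, for a word of size $\ell$ in $\Gamma_s$,
the degree $s$ term of its Magnus expansion is a Lie polynomial whose coefficients
have absolute values adding up to at most $\ell^s$. Each multihomogeneous part of it
involves at most $s$ letters. So it is a signed sum of at most $C\ell^s$ brackets, each
of weight at most $s\ell$.

For a simplicial group, write $N_j=\bigcap_{i\geq 1}\ker d_i$ for the Moore complex,
with differential $d_0$. A functor applied degreewise preserves simplicial homotopies.
So the cone of
\begin{equation}
\label{lie}
L_s\psi\colon NL_sK(E)\to NL_sA
\end{equation}
has the following property: \emph{every cycle of size $\ell$ is the boundary of an
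element of size at most $(P\ell)^C$.}

We now construct a simplicial group $H$, degreewise free nilpotent of class $r-1$, with
abelianization $K(E)$. We also construct a homomorphism $\phi\colon H\to G/\Gamma_r$
which lifts $\psi$. The generators of $H$ will be the basis elements $e$ of $E$ and
their degeneracies. For $e\in E_j$, we will have $d_ie=1$ for $i\geq 1$, while $d_0e$
and $\phi(e)$ will have size at most $P^C$.

For $j=0$, let $\phi(e)$ be a lift of $\psi(e)$ of the same size. Suppose that $H$ and
$\phi$ have been constructed in degrees $<j$, and let $e$ be a basis element of $E_j$.
We need elements $x\in N_{j-1}H$ and $y\in N_j(G/\Gamma_r)$, lifting $\partial e$ and
$\psi(e)$, such that
$$a=d_0x\qquad\text{and}\qquad b=\phi(x)^{-1}d_0y$$
are trivial. (For $j=1$ there is no $a$.) We can then set $d_0e=x$ and $\phi(e)=y$.

Any element $g$ of degree $m$ can be moved into $N_m$ by replacing it with
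$g\,(s_{i-1}d_ig)^{-1}$, successively for $i=m,\ldots,1$. This operation preserves
$\Gamma_s$, it fixes classes in $N_mL_s$, and it turns size $\ell$ into size at most
$(P\ell)^C$. So classes in $N_mL_s$ have lifts to $N_m\Gamma_s$ of polynomial size.

Start with such lifts $x$ and $y$ of $\partial e$ and $\psi(e)$. Then $a$ and $b$ lie in
$\Gamma_2$. Suppose that they lie in $\Gamma_s$, where $2\leq s<r$, and that $x$ and $y$
have size $\leq P^C$. The elements $a$ and $b$ belong to the Moore complexes, and
$$d_0a=1,\qquad d_0b=\phi(a)^{-1}.$$
So their classes $\bar a$ and $\bar b$ in $L_s$ form a cycle of size $\leq P^C$ in the
cone of (\ref{lie}). Hence there are $\bar x\in N_{j-1}L_sK(E)$ and $\bar y\in N_jL_sA$,
of size $\leq P^C$, with
$$d_0\bar x=\bar a,\qquad d_0\bar y-(L_s\psi)\bar x=\bar b.$$
Multiply $x$ and $y$ on the right by the inverses of normalized lifts of $\bar x$ and
$\bar y$. The new $a$ and $b$ lie in $\Gamma_{s+1}$. After $r-2$ steps they are trivial,
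and the sizes are still at most $P^C$. This completes the construction.

On the graded pieces of the lower central series, $\phi$ induces the homotopy
equivalences $L_s\psi$. So $\phi$ is a weak equivalence. By Curtis's theorem, the
composite
$$M\simeq\overline WG\to\overline W(G/\Gamma_r)\simeq\overline WH$$
is an isomorphism on homotopy groups in degrees $\leq n+1$. Deform it into the
$(n+2)$-skeleton $Z$ of $\overline WH$. The resulting map $M\to Z$ has the same
property.

The complex $Z$ depends only on the groups $H_0,\ldots,H_{n+1}$ and the simplicial
operators between them. These are determined by the ranks of $E_0,\ldots,E_{n+1}$ and
by the elements $d_0e$ for basis elements $e$ in those degrees. Call this list the
\emph{code} of $M$. It consists of at most $C$ elements, each of word length at most
$P^C$ in a free nilpotent group of bounded rank and class. Such groups have polynomial
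growth, so there are at most $P^C$ codes.

Suppose that $M$ and $M'$ have the same code. Since $\dim M=n$, the map $M\to Z$ lifts
up to homotopy to a map $g\colon M\to M'$. This map is an isomorphism on homotopy groups
in degrees $\leq n+1$, and hence on homology. So it is a homotopy equivalence. \qed

The proof gives one further fact. The code determines $E_{\leq n+1}$, and $\psi$ gives
isomorphisms
\begin{equation}
\label{mark}
H_j(M,\Z)\cong H_{j-1}(E)\qquad(1\leq j\leq n).
\end{equation}
These commute with the equivalence $g$. Indeed, abelianization and the projection
$\widetilde\Z[\overline WK(E)]\to\overline WK(E)$ give maps
$H_j(Z,\Z)\to H_{j-1}(E)$ which depend only on the code. Since $\phi$ lifts $\psi$,
their composites with $H_j(M,\Z)\to H_j(Z,\Z)$ are the isomorphisms (\ref{mark}).

\section{Polynomially many diffeomorphism types}

We can now prove the main result.

\begin{theorem}
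\label{diffeo}
For $n\neq 4$, the simply connected manifolds in $\M(n,D,v)$ have at most $v^{-C}$
diffeomorphism types. For $n=4$, they have at most $v^{-C}$ homeomorphism types.
\end{theorem}

The remaining point is to bound the Pontryagin classes. Chern-Weil theory does not help,
since there is no upper bound on curvature. We bound them by signatures instead, using
flat bundles as in Gromov's proof of Novikov's theorem on their topological invariance
\cite{Signatures}. Let $L(M)$ be the total Hirzebruch class.

\begin{lemma}
\label{signature}
Let $W\in\M(n,D,v)$ be oriented. Let $m\geq 3$ be odd, with $n-m$ a nonnegative multiple
of $4$, and let $u$ generate $H^m(S^m,\Z)$. For any $P^a$-Lipschitz map
$f\colon W\to S^m$, the number $\langle L(W)f^*u,[W]\rangle$ lies in a set of at most
$P^C$ rational numbers. This set and the constant $C$ depend on $a$, but not on $W$ or
$f$.
\end{lemma}

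{\bf Proof. }Write $m=2l+1$, and let $B$ be the product of $l$ closed surfaces of genus
2. It embeds in $\R^m$ with a collar. This follows by induction on $l$: the collar of a
hypersurface, times $\R^2$, contains the product of the hypersurface with a surface. Fix
an embedding $B\times[-1,1]\subset S^m$.

A Fuchsian representation into $SU(1,1)$ gives a flat Hermitian bundle of signature
$(1,1)$ on a surface, whose positive and negative line bundles have different degrees. Let
$\F=\F_+\oplus\F_-$ be the exterior tensor product of $l$ copies of this bundle, split into
positive and negative parts. Then $\ch(\F_+)-\ch(\F_-)$ is a nonzero class in the top
degree of $B$.

Replace $f$ by a $C^0$-close smooth map which is transverse to $B\times\{-1,0,1\}$. Put
$$U=f^{-1}(B\times[-1,1]),\qquad V=f^{-1}(B\times\{0\}).$$
Then $U$ contains the $cP^{-a}$-neighborhood of $V$. We also write $\F$ for the pullback
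of $\F$ to $U$. The closed manifold $V$ has even dimension $2k=n-1$ and trivial normal
bundle. By the twisted signature theorem \cite{Lusztig, Meyer}, the signature of the
Hermitian intersection form on $H^k(V,\F)$ is
$$\sign(V,\F)=c_0\langle L(W)f^*u,[W]\rangle,$$
where $c_0\neq 0$ depends only on $n$ and $m$. The left side is an integer, so it
suffices to bound it by $P^C$.

The hypersurface $V$ cuts $U$ into two parts $U_+$ and $U_-$. Let
$I_\pm\subset H^k(V,\F)$ be the image of $H^k(U_\pm,\F)$. By Poincar\'e-Lefschetz duality,
$I_\pm^\perp\subset I_\pm$. By the Mayer-Vietoris sequence, $I=I_+\cap I_-$ is the image of
$H^k(U,\F)$. The space $I^\perp=I_+^\perp+I_-^\perp$ is a sum of two isotropic subspaces,
so the form on it has signature zero. The signature of a nondegenerate Hermitian form is
the sum of its signatures on any subspace and on the orthogonal space of that subspace.
Therefore $|\sign(V,\F)|\leq\dim I$.

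Apply Corollary \ref{nerve} to $W$, with $s=P^{-b}$ and $b$ large compared with $a$. The
inclusion $V\to U$ then factors up to homotopy through the subcomplex of $\N$ generated by
the simplices meeting $\pi(V)$. This subcomplex has at most $P^C$ simplices, and $\F$ has
rank $2^l$. So $\dim I\leq P^C$. \qed

\begin{lemma}
\label{pont}
Let $M\in\M(n,D,v)$ be oriented, and let $1\leq j\leq n$. Let $\alpha$ be an integral
$j$-cocycle on $S(M)$ with $|\alpha(\sigma)|\leq(Pw(\sigma))^a$ for all simplices
$\sigma$. Then $\langle L(M)\alpha,[M]\rangle$ lies in a set of at most $P^C$ rational
numbers. This set and the constant $C$ depend on $a$, but not on $M$ or $\alpha$.
\end{lemma}

{\bf Proof. }The number is zero unless $4$ divides $n-j$, so assume that it does. Take
$\N$ as in Corollary \ref{nerve}, with $s=P^{-C}$, and order its vertices. The simplicial
cocycle $\iota^*\alpha$ has values at most $P^C$ in absolute value. So its Whitney form has
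supremum norm at most $P^C$.

Let $\N'$ be the $k$-fold edgewise subdivision of $\N$, where $k$ is a sufficiently large
power of $P$, rounded up. Integrating the Whitney form gives a real cocycle $\omega$ on
$\N'$ with $|\omega|\leq 1$. We round it, as in \cite{CDMW}. Choose an integral cocycle
$\gamma$ on $\N'$ in the class of $\iota^*\alpha$, and write $\gamma=\omega+\delta\beta$
for a real cochain $\beta$. Then
$$\gamma-\delta\lfloor\beta\rfloor=\omega+\delta(\beta-\lfloor\beta\rfloor)$$
is an integral cocycle in the same class, with values at most $j+2$ in absolute value.

This cocycle is a simplicial map from $\N'$ to the standard model of $K(\Z,j)$. As
$\dim\N'\leq C$, the map lands in a fixed finite subcomplex $Q$. Let $\eta\in H^j(Q,\Z)$ be
the tautological class. Choose $t\geq 2$ large, with $j+t$ odd. By Serre's theorem on
rational stable cohomotopy, there is a map $Q\times S^t\to S^{j+t}$ which pulls the
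generator $u$ back to a nonzero multiple $N_0\,\eta\times[S^t]$ in rational cohomology. Fix
one such map, and take it to be Lipschitz on each closed simplex times $S^t$. Composing with
$\pi$, we get a $P^C$-Lipschitz map
$$f\colon M\times S^t\to S^{j+t}\qquad\text{with}\qquad f^*u=N_0\,\alpha\times[S^t].$$
The manifold $M\times S^t$ has curvature $\geq -1$, bounded diameter, and volume $\geq cv$.
Its Hirzebruch class is pulled back from $M$. Now apply Lemma \ref{signature}. \qed

{\bf Proof of Theorem \ref{diffeo}. }For $n\leq 3$, the manifolds are spheres. For $n=4$,
the homotopy type of a smooth simply connected closed manifold determines its homeomorphism
type, by Freedman's theorem, and so Theorem \ref{homotopy} applies. Let $n\geq 5$, and orient
each manifold.

For each code, choose integral cocycles of $E$ which give bases for $H^{j-1}(E,\Q)$,
$1\leq j\leq n$. There are at most $C$ of them, and by Cramer's rule we can take their entries
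to be at most $P^C$. For a manifold $M$ with this code, pull them back by a tame homotopy
inverse of $\psi$. This gives cocycles $\alpha$ on $S(M)$ as in Lemma \ref{pont}, which form a
basis for the rational cohomology of $M$ in positive degrees. Add the numbers
$\langle L(M)\alpha,[M]\rangle$ to the code. There are still at most $P^C$ possibilities.

Suppose that $M$ and $M'$ have the same enlarged code. By (\ref{mark}), the homotopy
equivalence $g\colon M\to M'$ matches up the classes $\alpha$. The number recorded for $j=n$
shows that $g$ preserves orientation. Hence it preserves the signature, which determines the
top component of $L$. By Poincar\'e duality, the other numbers show that $g^*L(M')=L(M)$. So
$g$ preserves the rational Pontryagin classes.

It remains to count the smooth manifolds with such an equivalence to a given $M'$. This is a
quantitative case of Sullivan's classification up to finite ambiguity \cite{Sullivan}. The
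Pontryagin classes give a map $G/O\to\prod_iK(\Z,4i)$ whose homotopy fiber $\Phi$ has finite
homotopy groups. The normal invariant of $g$, in $[M',G/O]$, maps to a collection of torsion
classes in $\prod_i H^{4i}(M',\Z)$. There are at most $P^C$ such collections, by Theorem
\ref{torsion}. By obstruction theory, each has at most $\prod_j|H^j(M',\pi_j\Phi)|$ lifts to
$[M',G/O]$. This product is at most $C$, because $H_*(M',\Z)$ has at most $C$ generators.
Finally, by simply connected surgery \cite{Browder}, manifolds with the same normal invariant
differ by connected sum with an element of the finite group $bP_{n+1}$. \qed

\begin{corollary}
For each $n\neq 4$ there is a number $C$ with the following properties.

(1) For $v\leq 1/2$, there are at most $v^{-C}$ diffeomorphism types of simply connected closed
$n$-manifolds with nonnegative sectional curvature and volume at least $v\,(\diam)^n$.

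(2) If $n$ is even and $0<\delta\leq 1/2$, there are at most $\delta^{-C}$ diffeomorphism types
of simply connected closed $n$-manifolds with sectional curvature between $\delta$ and $1$.
\end{corollary}

{\bf Proof. }For (1), scale the diameter to 1. For (2), the injectivity radius is at least
$\pi$ by Klingenberg's theorem, so the volume is at least that of the unit sphere. After
multiplying the metric by $\delta$, the diameter is at most $\pi$ and the volume is at least
$c\,\delta^{n/2}$. \qed

\section{Sharpness and some remaining questions}
\label{questions}

A lens space $S^3/(\Z/q)$ has curvature 1, volume $2\pi^2/q$, and $H_1=\Z/q$. So a power of
$1/v$ is needed in Theorem \ref{torsion}.

A power of $1/v$ is also needed in Theorems \ref{homotopy} and \ref{diffeo}, even to count
rational cohomology rings. In section 2 of \cite{Totaro}, Totaro constructs simply connected
7-manifolds with curvature $\geq -1$ and bounded diameter. They are the quotients of one
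Riemannian manifold, which has a free isometric action of $(S^1)^5$, by the kernels of
primitive characters $y$. For a prime $q$, take $y$ proportional to $x_0-qx_1+q^3x_3$, in his
notation. His calculation shows that the rational cohomology ring then determines the class of
$-q$ in $\Q^*/(\Q^*)^2$. The orbits of the kernel of $y$ have volume at most $C|y|\leq Cq^3$,
so the quotient has volume at least $cq^{-3}$. Counting primes, we see that for a suitable $D$
and all small $v$, the simply connected manifolds in $\M(7,D,v)$ have at least $v^{-1/4}$
rational cohomology rings.

The exponents in our proofs are very large, which suggests the first question.

{\bf Question 1. }For which $n$ and $D$ can the optimal exponent in Theorem \ref{diffeo} be
determined? In particular, is it zero when $n=5$?

The exponent is positive for $n=7$ and suitable $D$, as we have just seen. In dimension 6,
Totaro's examples show that the number of types is unbounded. In dimension 5, the issue is
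whether the torsion of $H_2(M,\Z)$ is bounded independently of $v$. A positive answer would show
that only finitely many simply connected 5-manifolds have nonnegative curvature. Our argument
does not give this.

{\bf Question 2. }Does Theorem \ref{homotopy} hold without simple connectivity?

Theorem \ref{thin} holds for all fundamental groups, but Curtis's theorem does not. One would
also have to count the manifolds within a homotopy type. Ottenburger recently gave positively
curved 5-manifolds of one homotopy type, with a fixed nontrivial cyclic fundamental group,
bounded curvature and bounded diameter, which represent infinitely many homeomorphism types
\cite{Ottenburger}.

\end{document}
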